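\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}

\title[Singular integrals and the Toeplitz algebra]
{Singular Integrals, Quasiconformal Maps, and the Toeplitz Algebra}
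\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sang recently proved that the Ces\`aro operator belongs to the Toeplitz algebra. That algebra is a corner of the $C^*$-algebra $\bS$ generated by the bounded functions and the Hilbert transform. On $\R^n$ one uses the Riesz transforms instead. We give a necessary and sufficient condition for a Calder\'on--Zygmund operator to belong to $\bS$. We deduce that $\bS$ contains the Cauchy integral of every chord-arc curve, and the Kato operator $\sqrt L(-\Delta)^{-1/2}$ of every elliptic operator $L=-\operatorname{div}A\nabla$ with bounded measurable complex coefficients. For $n\ge2$, we prove that a Sobolev change of variables preserves $\bS$ if and only if it is quasiconformal. This gives an algebra of singular integral operators, with a principal symbol, on every closed quasiconformal manifold. Finally, we determine which Hankel operators belong to the Toeplitz algebra.
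\end{abstract}

\maketitle

\section{Introduction}

Let $\bT$ be the $C^*$-algebra generated by all bounded Toeplitz operators on the Hardy space $H^2$. By the Cayley transform, we regard $H^2$ as a subspace of $L^2(\R)$, with orthogonal projection $P$.

We identify a bounded function with its multiplication operator, and write $\Lambda_m$ for the Fourier multiplier with symbol $m$. Functions on $\mathbb S^{n-1}$ are extended to $\R^n\setminus\{0\}$ by homogeneity of degree zero. Let $\bS=\bS(\R^n)$ be the $C^*$-algebra on $L^2(\R^n)$ generated by $L^\infty(\R^n)$ and the Riesz transforms $R_1,\dots,R_n$. It contains $\Lambda_m$ for all $m\in C(\mathbb S^{n-1})$. For $n=1$ it is generated by $L^\infty$ and $P$, so
\begin{equation}\label{corner}
P\,\bS(\R)\,P=\bT .
\end{equation}

Let $T^{x,t}$ denote the operator $T$ written in the coordinate $y\mapsto x+ty$. For $T\in\bS$ and almost every $x$,
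\begin{equation}\label{symbol}
T^{x,t}\longrightarrow\Lambda_{\sigma(T)(x,\cdot)}\quad\text{strongly as }t\to0 .
\end{equation}
Indeed, this holds for the generators by Lebesgue's differentiation theorem, and it passes to sums, products and norm limits. The resulting $*$-homomorphism $\sigma:\bS\to L^\infty(\R^n)\otimes C(\mathbb S^{n-1})$ is the \emph{principal symbol}; compare Douglas \cite{Douglas} and Sukochev and Zanin \cite{SZ}. Its kernel is large, and the symbol says little about whether a given operator lies in $\bS$.

Barr\'{\i}a and Halmos \cite{BH} raised this membership problem for the Ces\`aro operator. Sang \cite{Sang} solved it, and also determined the Rhaly operators in $\bT$. Bellavita and Stylogiannis \cite{BS} gave another solution, which covers a class of discrete Mellin convolutions. Each of these operators is attached to a single point of the circle. The main operators of harmonic analysis, in contrast, may be irregular at all points and all scales. Two examples are the Cauchy integral of a Lipschitz curve \cite{CMM} and the square root in Kato's problem \cite{AHLMT}.

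\smallskip
\textbf{Question 1.} \emph{Which Calder\'on--Zygmund operators belong to $\bS$? Does $\bS$ contain the Cauchy integral and the Kato square root?}
\smallskip

The second question concerns coordinates. For continuous coefficients, the algebra and its symbol are locally invariant under diffeomorphisms; see Kordyukov, Sukochev and Zanin \cite{KSZ}. That algebra is not invariant under bi-Lipschitz maps. Index theory on Lipschitz and quasiconformal manifolds, due to Teleman \cite{Teleman} and to Connes, Sullivan and Teleman \cite{CST}, uses particular operators on differential forms in place of a general calculus.

\smallskip
\textbf{Question 2.} \emph{Which changes of variables preserve $\bS$?}
\smallskip

The third question is older. The Hilbert matrix lies in $\bT$ (see \cite{BS}), while Power \cite{Power} found Hankel operators outside $\bT$. There are even examples that essentially commute with the shift \cite{Barria,CGIZ}.

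\smallskip
\textbf{Question 3.} \emph{Which Hankel operators belong to $\bT$?}
\smallskip

We answer all three. The following notation is used throughout.
\begin{itemize}
\item $\cD$ is the set of dyadic cubes, and $Q_0=[0,1)^n$. The map $\tau_Q(y)=x_Q+\ell(Q)y$ takes $Q_0$ onto $Q$. We put $b^Q=b\circ\tau_Q$ and $T^Q=T^{x_Q,\ell(Q)}$. The mean of $b$ on $Q$ is $\av b_Q$.
\item A family $\cC\subset\cD$ is \emph{Carleson}, with constant $\kappa$, if $\sum_{Q\in\cC,\,Q\subset R}|Q|\le\kappa|R|$ for all $R\in\cD$.
\item The \emph{jump set} of a function $v$ on $\cD$ is $\{Q:v(Q)\ne v(\widehat Q)\}$, where $\widehat Q$ is the parent of $Q$.
\item $\cV$ is the uniform closure of the finite-valued functions on $\cD$ whose jump sets are Carleson. It is a commutative $C^*$-algebra.
\item An ultrafilter $\omega$ on $\cD$ is \emph{generic} if it contains no Carleson family. We write $v(\omega)=\lim_\omega v(Q)$, and $T^\omega$ for the weak limit of $T^Q$ along $\omega$.
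\end{itemize}

\begin{definition}\label{tame}
A bounded operator $T$ on $L^2(\R^n)$ is \emph{tame} if
\begin{enumerate}
\item[(i)] the function $Q\mapsto\langle T^Q\varphi,\psi\rangle$ belongs to $\cV$ for all $\varphi,\psi\in L^2$;
\item[(ii)] $T^\omega$ commutes with translations and dilations for every generic $\omega$.
\end{enumerate}
\end{definition}

A \emph{Calder\'on--Zygmund operator} is a bounded operator on $L^2$ whose kernel off the diagonal satisfies the usual size and H\"older estimates, recalled in \eqref{standard}.

\begin{theorem}\label{main1}
Every operator in $\bS$ is tame. A Calder\'on--Zygmund operator belongs to $\bS$ if and only if it is tame. In particular, a Calder\'on--Zygmund operator $T=PTP$ on $\R$ belongs to $\bT$ if and only if it is tame.
\end{theorem}

\begin{theorem}\label{main2}
\begin{enumerate}
\item Let $\Gamma:\R^n\to\R^d$ be a bi-Lipschitz embedding. Let $k\in C^\infty(\R^d\setminus\{0\})$ be odd and homogeneous of degree $-n$. Then the principal value operator with kernel $k(\Gamma(x)-\Gamma(y))$ belongs to $\bS$.
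\item Let $D$ be a self-adjoint homogeneous first order differential operator on $L^2(\R^n;\mathbb C^N)$ with constant coefficients and symbol $D(\xi)$. Assume that $\|\nabla u\|\le C\|Du\|$ for $u\in\operatorname{dom}D\cap\overline{\ran D}$. Let $B\in L^\infty(\R^n;M_N)$ satisfy $\operatorname{Re}B\ge c_0>0$. Then $\sgn(DB)\in M_N(\bS)$, and its symbol is $\sgn(D(\xi)B(x))$.
\item Let $L=-\operatorname{div}A\nabla$, where $A\in L^\infty(\R^n;M_n)$ and $\operatorname{Re}A\ge c_0>0$. Then $\sqrt L(-\Delta)^{-1/2}\in\bS$, and its symbol is $(A(x)\xi\cdot\xi)^{1/2}/|\xi|$.
\end{enumerate}
\end{theorem}

Thus all these operators are norm limits of finite sums of finite products of bounded functions and classical Riesz transforms. Their boundedness is known \cite{CMM,David,AHLMT,AKM}, and we use it.

\begin{theorem}\label{main3}
Let $n\ge2$. Let $f$ be a homeomorphism of $\R^n$ of class $W^{1,n}_{\rm loc}$ with $\det f'\ne0$ almost everywhere, and put $U_fg=|\det f'|^{1/2}\,g\circ f$. Then $U_f\bS U_f^*=\bS$ if and only if $f$ is quasiconformal. In this case,
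\begin{equation}\label{equiv}
\sigma(U_fTU_f^*)(x,\xi)=\sigma(T)\bigl(f(x),(f'(x)^{\mathsf T})^{-1}\xi\bigr),\qquad T\in\bS .
\end{equation}
\end{theorem}

Consequently, $\bS$ and $\sigma$ are defined on every closed quasiconformal manifold (Corollary \ref{manifold}). By Sullivan's theorem \cite{Sullivan}, this includes every closed topological manifold of dimension $n\ge2$, $n\ne4$. Operators with symbol zero need not be compact, so we do not claim an index theorem.

For the last result, let $H_\phi g=PJ(\phi g)$ be the Hankel operator on the circle, where $(Jg)(z)=\bar zg(\bar z)$. Let $k_z$ be the normalized reproducing kernel of $H^2$ at $z\in\mathbb D$.

\begin{theorem}\label{main4}
Let $\phi\in L^\infty(\mathbb T)$. Then $H_\phi\in\bT$ if and only if
\[
\|H_\phi k_z\|\to0\qquad\text{as}\qquad \frac{|\operatorname{Im}z|}{1-|z|}\to\infty .
\]
\end{theorem}

Several of our tools adapt known ideas. The algebra $\cV$ is modelled on Bishop's description of the algebra generated by bounded harmonic functions \cite{Bishop}. The $T^\omega$ are limit operators in the spirit of \cite{RRS}. The kernels of Section 2 are those of sparse domination \cite{Lerner}. Lemma \ref{twoscale} is related to two-scale convergence and to Tartar's $H$-measures \cite{Tartar}. Lemma \ref{haar} is the Haar estimate from the proof of the $T(1)$ and $T(b)$ theorems \cite{CJS}. That quasiconformal maps are nearly affine outside a Carleson family is known \cite{Azzam}; we prove the form that we need.

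In Section 2 we show that sparse kernels define operators in $\bS$. Section 3 proves that the operators in $\bS$ are tame, and Section 4 proves the converse for Calder\'on--Zygmund operators. Sections 5, 6 and 7 treat square roots, quasiconformal maps and Hankel operators.

\section{Sparse kernels}

We write $a\otimes b$ for the operator with kernel $a(x)b(y)$, and $\mathsf M$ for the maximal operator. If $\cC$ is Carleson with constant $\kappa$, the Carleson embedding theorem gives
\begin{equation}\label{embed}
\sum_{Q\in\cC}|Q|\inf_Q|u|^2\le4\kappa\|u\|_2^2 .
\end{equation}
Two cubes are \emph{$r$-close} if the ratio of their sides lies in $[1/r,r]$ and their distance is at most $r$ times the larger side. The cubes that are $r$-close to some member of a Carleson family form a Carleson family. So does a finite union of Carleson families.

\begin{lemma}\label{decouple}
Let $\cA$ be a family in a dyadic grid with Carleson constant $2$, and let $0<\delta\le1$. For $Q\in\cA$, let $G_Q\subset\frac{11}{12}Q$ satisfy $|G_Q|\le\delta^2|Q|$. Suppose that $G_Q\cap Q'=\emptyset$ whenever $Q'\in\cA$ and $Q'\subsetneq Q$. Put $G=\bigcup G_Q$. Then
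\[
\Bigl\|\chi_GR_j\chi_G-\sum_{Q\in\cA}\chi_{G_Q}R_j\chi_{G_Q}\Bigr\|\le C_n\delta .
\]
\end{lemma}

\begin{proof}
The sets $G_Q$ are disjoint. Let $f,g$ be unit vectors supported in finitely many of them. Put $f_Q=\chi_{G_Q}f$ and $c_Q=\|f_Q\|_1/|Q|$, and define $g_Q,d_Q$ in the same way from $g$. Then $\sum c_Q^2|Q|\le\delta^2$. Let $w_Q(x)=(1+|x-x_Q|/\ell(Q))^{-n-1}$. Since $\int w_Q|h|\lesssim|Q|\inf_Q\mathsf Mh$, duality and \eqref{embed} give
\begin{equation}\label{tails}
\Bigl\|\sum c_Qw_Q\Bigr\|_2+\Bigl\|\sum d_Qw_Q\Bigr\|_2\lesssim\delta .
\end{equation}

Let $\tilde f_Q$ be the multiple of a fixed smooth bump, rescaled to $\frac{11}{12}Q$, that has the same integral as $f_Q$. Put $f'_Q=f_Q-\tilde f_Q$. Then
\[
|\tilde f_Q|\lesssim c_Q\chi_Q,\qquad \|R_j\tilde f_Q\|_\infty\lesssim c_Q,\qquad |R_jf'_Q|\lesssim c_Qw_Q\ \text{ outside }Q .
\]
The same holds for $g$. Replacing all $f_Q,g_Q$ by $f_Q',g_Q'$ changes both $\langle R_jf,g\rangle$ and $\sum\langle R_jf_Q,g_Q\rangle$ by $O(\delta)$.

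It remains to sum the terms $\langle R_jf'_{Q'},g'_Q\rangle$ with $Q'\ne Q$. By symmetry, assume that $\ell(Q')\le\ell(Q)$. Then $g_Q$ vanishes on $Q'$, and
\[
|\langle R_jf'_{Q'},g'_Q\rangle|\lesssim c_{Q'}\int w_{Q'}\,(|g_Q|+d_Q\chi_Q).
\]
Here, when $Q'\subset Q$, the term containing $\tilde g_Q$ is estimated by $\|f'_{Q'}\|_1\|R_j\tilde g_Q\|_\infty$. By \eqref{tails}, the sum is $O(\delta)$.
\end{proof}

\begin{theorem}\label{sparse}
Let $\cC$ be a Carleson family, $\lambda\ge1$ and $p>2$. For $Q\in\cC$, let $K_Q$ be an integral operator with kernel supported in $\lambda Q\times\lambda Q$. Suppose that the kernels of the rescaled operators $K_Q^Q$ are bounded in $L^p(\R^{2n})$. Then $\sum_{Q\in\cC}K_Q$ converges weakly and belongs to $\bS$.
\end{theorem}

\begin{proof}
Fix $2<q<\min(p,4)$. Applying \eqref{embed} to $(\mathsf M|f|^{q'})^{1/q'}$ and $(\mathsf M|g|^{q'})^{1/q'}$, we get
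\begin{equation}\label{sparsebound}
\sum_{Q\in\cC}|\langle K_Qf,g\rangle|\lesssim\sup_Q\|K_Q^Q\|_{L^{q'}\to L^q}\|f\|_2\|g\|_2 .
\end{equation}
Hence we may make changes that are uniformly small in this norm.

\emph{Step 1: rank one.} By truncation, we may assume that the kernels of $K_Q^Q$ are uniformly bounded. Then $K_Q^Q$ has $O(\delta^{-2})$ singular values above $\delta$, and their singular vectors are $O(\delta^{-1})$ in $L^\infty$. The rest of the singular value expansion has norm at most $\delta$ on $L^2$. It is obtained from $K_Q^Q$ by multiplying by an orthogonal projection, on either side. So it is bounded from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$, uniformly in $\delta$. By interpolation it is uniformly bounded from $L^{4/3}$ to $L^4$, and therefore small from $L^{q'}$ to $L^q$. We may thus assume that $K_Q=|Q|^{-1}a_Q\otimes b_Q$ with $|a_Q|,|b_Q|\le\chi_{\lambda Q}$.

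\emph{Step 2: disjoint supports.} Let $N_Q=\sum\chi_{\lambda R}$, summed over $R\in\cC$ with $\ell(R)\le\ell(Q)$. Then $\int_{\lambda Q}N_Q\lesssim|Q|$. With a small error, we may restrict $a_Q$ and $b_Q$ to $\{x\in\lambda Q:N_Q(x)\le L\}$, where $L$ is large. No point lies in more than $L$ of these sets. After enumerating $\cC$, we can therefore cut each set into $L$ pieces so that the $i$th pieces are pairwise disjoint for every $i$. Since $L^\infty\subset\bS$, it suffices to treat
\[
\sum_{Q\in\cC}|Q|^{-1}\chi_{E_Q}\otimes\chi_{F_Q},
\]
where the sets $E_Q\subset\lambda Q$ are pairwise disjoint, and so are the sets $F_Q\subset\lambda Q$. From now on, sums over $Q$ are orthogonal direct sums.

\emph{Step 3: the Riesz kernel.} Cut $\lambda Q_0$ into $N^n$ equal closed cubes. The pairs of cubes that touch contribute $O(N^{-n})$ in norm. So we may assume that $E_Q\subset\tau_Q(A)$ and $F_Q\subset\tau_Q(B)$ for two fixed disjoint closed cubes $A,B$. On $A\times B$ we have
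\[
1=\sum_j\frac{x_j-y_j}{|x-y|^{n+1}}\,g_j(x,y)
\]
with continuous $g_j$. Approximating the $g_j$ by polynomials, we see that it suffices to prove that $Y=\sum_Q\chi_{E_Q}R_j\chi_{F_Q}$ belongs to $\bS$.

\emph{Step 4: separation.} Let $M\ge2\lambda$ be large. By the one-third trick, each cube $MQ$ lies in a cube $Q^*$ from one of $3^n$ fixed dyadic grids, with $\ell(Q^*)\le6M\ell(Q)$. Then $\lambda Q\subset\frac{11}{12}Q^*$. Split $\cC$ into finitely many parts, on each of which $Q\mapsto Q^*$ is injective and takes values in one grid. The image of a part is Carleson, with some constant $\kappa'$.

Under inclusion this image is a forest. Number its generations by integers. The total measure of the $k$th generation below $Q^*$ decreases with $k$, so it is at most $\kappa'|Q^*|/k$. Split again according to the generation modulo a large $k$. In each resulting class, the union $Z_Q$ of the cubes $Q'^*\subsetneq Q^*$ has measure at most $|Q|/M$. In particular, the cubes $Q^*$ of a class have Carleson constant $2$.

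The Riesz kernel is $O(|Q|^{-1})$ on $E_Q\times F_Q$. Hence removing $Z_Q$ from $E_Q$ and $F_Q$ changes $Y$ by $O(M^{-1/2})$. After this removal, let $E^c$ and $F^c$ be the unions of the $E_Q$ and of the $F_Q$ in the class $c$. By Lemma \ref{decouple}, the part of $Y$ belonging to $c$ differs from $\chi_{E^c}R_j\chi_{F^c}$ by $O(M^{-n/2})$. The errors for different classes again form an orthogonal direct sum. Thus $Y$ is within $O(M^{-1/2})$ of the finite sum $\sum_c\chi_{E^c}R_j\chi_{F^c}\in\bS$.
\end{proof}

For example, the intervals $[0,2^k)$ show that the Hardy operator $g\mapsto x^{-1}\int_0^xg$ belongs to $\bS(\R)$. This is the operator behind the Ces\`aro operator in \cite{Sang}.

Let $\Delta_Q$ be the martingale difference on $Q$, and let $\E_t$ be the averaging operator over the dyadic cubes with $\ell(Q)/2<t\le\ell(Q)$. The dyadic cubes with a vertex at the origin form a Carleson family $\cC_0$. If $\cC\supset\cC_0$, every $Q\in\cD$ lies in a smallest cube $S(Q)\in\cC$. We call $\{Q:S(Q)=S\}$ the \emph{tree} of $S$.

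\begin{corollary}\label{dyadic}
The following operators belong to $\bS$.
\begin{enumerate}
\item The projection $\Delta_\cA=\sum_{Q\in\cA}\Delta_Q$, if $\chi_\cA$ has a Carleson jump set.
\item The paraproduct $\Pi f=\sum_Q\av f_Q\beta_Q$, if $\beta_Q\in\ran\Delta_Q$ and $\sum_{Q\subset R}\|\beta_Q\|_2^2\lesssim|R|$.
\item The operator $f\mapsto\sum_Qa_Q\av f_Q\chi_Q$, if $\sum_{Q\subset R}|a_Q||Q|\lesssim|R|$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Put $v=\chi_\cA$. For almost every $x$, the value $v(Q)$ is eventually a constant $v_\infty(x)$ as $Q$ shrinks to $x$. Summation by parts gives
\[
\Delta_\cA=v_\infty-\sum_Q\bigl(v(Q)-v(\widehat Q)\bigr)|Q|^{-1}\chi_Q\otimes\chi_Q,
\]
and Theorem \ref{sparse} applies.

(2) Select the cubes of $\cC_0$ and proceed downwards. If $S$ is the last selected cube above $Q$, select $Q$ when $\sum_{Q\subset Q'\subsetneq S}\|\beta_{Q'}\|_2^2/|Q'|>\eps^2$. For the selected cubes containing a given point, these sums have no common terms. Integration shows that the selected family $\cC$ is Carleson.

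Put $b_S=\sum\beta_Q$ and $f_S=\sum\Delta_Qf$, both summed over the tree of $S$. By the John--Nirenberg inequality and Theorem \ref{sparse}, the operator $f\mapsto\sum_{S\in\cC}\av f_Sb_S$ belongs to $\bS$. Moreover,
\[
\Bigl\|\Pi f-\sum_S\av f_Sb_S\Bigr\|^2=\sum_S\sum_{\substack{S(Q)=S\\ Q\ne S}}|\av{f_S}_Q|^2\|\beta_Q\|^2\le\eps^2\sum_S\|\mathsf Mf_S\|^2\lesssim\eps^2\|f\|^2 .
\]

(3) This operator has the form $\Pi_1^*\Pi_2$ for two paraproducts.
\end{proof}

\section{A necessary condition for membership in $\bS$}

A family that is not Carleson belongs to some generic ultrafilter. So if $v$ is bounded and $|v(\omega)|<\eps$ for all generic $\omega$, then $\{|v|\ge\eps\}$ is Carleson. Bounded functions supported on Carleson families lie in $\cV$, and hence $\dist(v,\cV)\le\eps$. Together with Tietze's theorem, this gives the following lemma.

\begin{lemma}\label{compose}
Let $v\in\cV^d$, and let $\Phi$ be continuous on a compact set containing all the generic limits $v(\omega)$. If $F$ is bounded on $\cD$ and $F(\omega)=\Phi(v(\omega))$ for all generic $\omega$, then $F\in\cV$.
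\end{lemma}

\begin{lemma}\label{stop}
\begin{enumerate}
\item If $\beta\in\mathrm{BMO}$ and $\eps>0$, there is a Carleson family $\cC\supset\cC_0$ such that $|\av\beta_Q-\av\beta_{S(Q)}|\le\eps$ for all $Q$.
\item If $b\in L^\infty$, then $Q\mapsto\av b_Q$ belongs to $\cV$, and $b^Q-\av b_Q\to0$ weak$^*$ along every generic ultrafilter.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Select the cubes of $\cC_0$, proceed downwards, and select a cube whenever the inequality would fail. For $S\in\cC$, let $S^+$ be the next larger selected cube. The sums of $\Delta_Q\beta$ over different trees are orthogonal, and the sum for $S^+$ equals $\av\beta_S-\av\beta_{S^+}$ on $S$. Hence
\[
\eps^2\sum_{S\in\cC\setminus\cC_0,\ S^+\subset R}|S|\le\int_R|\beta-\av\beta_R|^2\lesssim|R| .
\]
The other cubes of $\cC\setminus\cC_0$ inside $R$ are disjoint.

(2) The first assertion follows from (1). If $\eta\in C_c^\infty$ has mean zero, the Littlewood--Paley inequality gives $\sum_{Q\subset R}|\int b^Q\eta|^2|Q|\lesssim|R|$. Thus $\int b^Q\eta\to0$ along generic ultrafilters. These $\eta$, together with $\chi_{Q_0}$, span a dense subspace of $L^1$.
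\end{proof}

For $\beta\in\mathrm{BMO}$, put $\beta^{[Q]}=\beta^Q-\av\beta_Q$.

\begin{lemma}\label{trig}
Let $\beta\in\mathrm{BMO}$ be real, $\Phi\in C(\R)$ and $1\le p<\infty$. Suppose that the functions $|\Phi(\beta^{[Q]})|^p$ are uniformly integrable on each ball. Then, on each ball, $\Phi(\beta^{[Q]})$ can be approximated in $L^p$, uniformly in $Q$, by finite sums $\sum_jv_j(Q)b_j^Q$ with $v_j\in\cV$ and $b_j\in L^\infty$.

Consequently, for $a\in L^\infty$, the function $c(Q)=\int_{Q_0}a^Q\Phi(\beta^{[Q]})$ belongs to $\cV$. Along a generic $\omega$, the functions $a^Q\Phi(\beta^{[Q]})$ tend to the constant $c(\omega)$ as distributions.
\end{lemma}

\begin{proof}
By uniform integrability, we may assume that $\Phi$ is bounded. The functions $\beta^{[Q]}$ are bounded in $L^1$ of the ball. So we may replace $\Phi$ by a trigonometric polynomial that is bounded by $\|\Phi\|_\infty+1$ and is close to $\Phi$ on a long interval. Finally, $e^{is\beta^{[Q]}}=e^{-is\av\beta_Q}(e^{is\beta})^Q$, and the first factor belongs to $\cV$ by Lemma \ref{stop}(1). The consequences follow from Lemma \ref{stop}(2).
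\end{proof}

Let $\mathcal M$ be the $C^*$-algebra of functions $m=m_\infty+m_0$, where $m_\infty\in C(\mathbb S^{n-1})$ and $m_0\in L^\infty(\R^n)$ tends to zero at infinity.

\begin{lemma}\label{twoscale}
Let $m\in\mathcal M$ with $m_\infty$ smooth, $b\in L^\infty$ and $\varphi\in C_c^\infty$. Put $\beta=\Lambda_{m_\infty}b\in\mathrm{BMO}$. Along every generic ultrafilter,
\[
\bigl\|\Lambda_m(b^Q\varphi)-\av b_Q\Lambda_m\varphi-\beta^{[Q]}\varphi\bigr\|_2\to0 .
\]
\end{lemma}

\begin{proof}
Let $B$ be a ball containing the support of $\varphi$, and put $g_Q=\chi_{2B}(b^Q-\av b_Q)$. Then $g_Q\to0$ weakly in $L^2$. The operators $\Lambda_{m_0}\varphi$ and $[\Lambda_{m_\infty},\varphi]$ are compact. Hence $\Lambda_m(\varphi g_Q)-\varphi\Lambda_{m_\infty}g_Q\to0$ in norm.

On $B$, the function $\beta^{[Q]}-\Lambda_{m_\infty}g_Q$ comes, up to a constant, from the values of $b^Q-\av b_Q$ outside $2B$. So its gradient is uniformly bounded there. It is bounded in $L^2(B)$, and it tends weakly to zero by Lemma \ref{trig}, applied to $\operatorname{Re}\beta$ and $\operatorname{Im}\beta$. Therefore it tends to zero in $L^2(B)$.
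\end{proof}

For Section 5 we need a version with a parameter. Let $\mathfrak B$ be the $C^*$-algebra of bounded families $(A_t)_{t>0}$ generated by the constant families $b\in L^\infty$ and the families $(\Lambda_{m(t\cdot)})$, $m\in\mathcal M$. Put $A_s^Q=(A_{s\ell(Q)})^Q$. For the generators, these operators are $b^Q$ and $\Lambda_{m(s\cdot)}$.

\begin{proposition}\label{necessary}
Let $A\in\mathfrak B$. The function $Q\mapsto\langle A_s^Q\varphi,\psi\rangle$ belongs to $\cV$ for all $s>0$ and $\varphi,\psi\in L^2$. For every generic $\omega$, there is $a\in\mathcal M$ such that $A_s^Q\to\Lambda_{a(s\cdot)}$ weakly along $\omega$, for all $s>0$. In particular, every operator in $\bS$ is tame.
\end{proposition}

\begin{proof}
Give the bounded families $(f_Q)_{Q\in\cD}$ in $L^2$ the seminorm $\sup_\omega\lim_\omega\|f_Q\|$, where $\omega$ is generic. Let $\mathcal X$ be the closed span of the families $(v(Q)b^Q\varphi)$ with $v\in\cV$, $b\in L^\infty$ and $\varphi\in L^2$. By Lemma \ref{trig}, it contains $(\beta^{[Q]}\varphi)$ for $\beta\in\mathrm{BMO}$ and $\varphi\in C_c^\infty$. By Lemma \ref{twoscale} and density, $\mathcal X$ is invariant under all $\Lambda_m$, $m\in\mathcal M$. Hence it is invariant under $(A_s^Q)_Q$. If $(f_Q)\in\mathcal X$, then $\langle f_Q,\psi\rangle$ belongs to $\cV$, by Lemma \ref{stop}(2) and the first paragraph of this section. This proves the first assertion.

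Fix $\omega$. Let $\mathcal H$ be the Hilbert space obtained from $L^\infty$ and the form $\lim_\omega\av{b\bar c}_Q$. Let $e$ be its projection onto the constants. By Lemma \ref{stop}(2), the map $(b^Q\varphi)\mapsto b\otimes\varphi$ identifies the Hilbert space obtained from $\mathcal X$ and $\lim_\omega\langle f_Q,g_Q\rangle$ with the tensor product $\mathcal H\otimes L^2$.

A family $(\beta^{[Q]}\varphi)$ corresponds to $\zeta\otimes\varphi$ with $\zeta$ independent of $\varphi$. Indeed, Lemma \ref{trig} on increasing balls gives $\zeta_k\in\mathcal H$ such that $\zeta_k\otimes\varphi$ converges to this family for every $\varphi\in C_c^\infty$. By Lemma \ref{twoscale}, if $m_\infty$ is smooth, then $\Lambda_{m(s\cdot)}$ acts as
\[
e\otimes\Lambda_{m(s\cdot)}+L_m\otimes I,
\]
where $L_m$ is bounded and independent of $s$. Also, $(b^Q)$ acts on the first factor only. So a product of generators, compressed to $1\otimes L^2$, has the form $\Lambda_{a(s\cdot)}$ with $a\in\mathcal M$. This compression is the weak limit of $A_s^Q$, and the conclusion passes to norm limits.

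For a constant family $T\in\bS$, we get $T^\omega=\Lambda_{a(s\cdot)}$ for all $s$. So $T^\omega$ commutes with translations and dilations.
\end{proof}

\section{Calder\'on--Zygmund operators}

Let $w\in A_\infty$ and $d\mu=w\,dx$. Let $h_Q^i$, $1\le i<2^n$, be the usual real Haar functions. Applying the Gram--Schmidt process in $L^2(\mu)$ to $\chi_Q,h_Q^1,h_Q^2,\dots$ and discarding the first vector, we get an orthonormal basis $\{h_Q^{\mu,i}\}$ of $L^2(\mu)$. It satisfies $|h_Q^{\mu,i}|\lesssim\mu(Q)^{-1/2}$. We usually omit $i$. For an operator $T$, let $T_{(r)}$ be obtained by keeping only the Haar matrix entries of $r$-close cubes.

Put $V(x,y)=\mu(B(x,|x-y|))$. A Calder\'on--Zygmund operator on $L^2(\mu)$ is a bounded operator whose kernel with respect to $\mu$ satisfies, for some $\alpha\in(0,1]$ and all $|x-x'|\le|x-y|/2$,
\begin{equation}\label{standard}
|K(x,y)|\le\frac C{V(x,y)},\qquad |K(x,y)-K(x',y)|\le\frac{C\,|x-x'|^\alpha}{|x-y|^\alpha V(x,y)},
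\end{equation}
together with the same estimates for $K(y,x)$. When $w=1$, the functions $T1$ and $T^*1$ lie in $\mathrm{BMO}$. Their martingale differences define paraproducts $\Pi$ and $\Pi'$.

\begin{lemma}\label{haar}
Let $T$ be a Calder\'on--Zygmund operator on $L^2(\mu)$. Consider the following two cases.
\begin{enumerate}
\item[(a)] $\int Th_Q^\mu\,d\mu=\int T^*h_Q^\mu\,d\mu=0$ for all $Q$, and $T_0=T$.
\item[(b)] $w=1$, and $T_0=T-\Pi-\Pi'^*$.
\end{enumerate}
In both cases, the Haar matrix of $T_0$ is dominated entrywise by a nonnegative matrix $\Omega$ with $\|\Omega-\Omega_{(r)}\|\to0$ as $r\to\infty$. The matrix $\Omega$ depends only on $w$, a bound for $\|T\|$, and the constants in \eqref{standard}.
\end{lemma}

\begin{proof}
Let $z_Q$ be the center of $Q$. By \eqref{standard}, outside a fixed multiple of $Q$,
\[
|Th_Q^\mu(x)|\lesssim\frac{\mu(Q)^{1/2}\ell(Q)^\alpha}{|x-z_Q|^\alpha V(x,z_Q)} .
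\]
With the $L^2$ bound, this gives $\int_{|x-z_Q|>t\ell(Q)}|Th_Q^\mu|\,d\mu\lesssim(1+t)^{-\alpha}\mu(Q)^{1/2}$ for $t\ge0$.

By symmetry, consider $t_{QR}=\langle T_0h_Q^\mu,h_R^\mu\rangle$ with $\ell(R)=2^j\ell(Q)$, $j\ge0$. In both cases,
$t_{QR}=\int Th_Q^\mu\,(h_R^\mu-c)\,d\mu$, where $c$ is the $\mu$-mean of $h_R^\mu$ on $Q$. Let $\Sigma_R$ be the union of the boundaries of the children of $R$, and let $d=\dist(Q,R)$. For a suitable $C_n$, we obtain
\[
|t_{QR}|\lesssim
\begin{cases}
\Bigl(\dfrac{\mu(Q)}{\mu(R)}\Bigr)^{1/2}\Bigl(1+\dfrac{\dist(Q,\Sigma_R)}{\ell(Q)}\Bigr)^{-\alpha},&d\le C_n\ell(R),\\[2ex]
\dfrac{(\mu(Q)\mu(R))^{1/2}}{\mu(B(z_R,d))}\Bigl(\dfrac{\ell(Q)}d\Bigr)^\alpha,&d>C_n\ell(R).
\end{cases}
\]
These bounds define $\Omega$.

Fix the two side lengths and apply Schur's test with the weights $\mu(Q)^{1/2}$. In the first range, the sum over $R$ has constant $O(1)$. The sum over $Q$ has constant
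\[
\lesssim\frac1{\mu(R)}\int_{CR}\Bigl(1+\frac{\dist(x,\Sigma_R)}{\ell(Q)}\Bigr)^{-\alpha}d\mu\lesssim2^{-j\theta}
\]
for some $\theta>0$, by the $A_\infty$ condition. In the part of the second range where $d>\rho\,\ell(R)$, both constants are $O((2^j\rho)^{-\alpha})$. For fixed $j$, the blocks of different side lengths form an orthogonal direct sum. Summing over $j$ finishes the proof.
\end{proof}

For each side length, there are only finitely many possibilities for the cubes of that size in the grid $\tau_Q^{-1}\cD$. So these grids converge along $\omega$ to a dyadic grid $\cD^\omega$. Its Haar functions form an orthonormal basis of $L^2$, on which $T^\omega$ can be computed.

\begin{proposition}\label{sufficient}
Let $T$ be tame, and suppose that $\|T-T_{(r)}\|\to0$. Suppose also that the generic limits $T^\omega$ are Calder\'on--Zygmund operators with uniform constants. Then $T\in\bS$.
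\end{proposition}

\begin{proof}
By condition (ii), $T^\omega=\Lambda_m$ with $m$ bounded and homogeneous. If $h$ is bounded, compactly supported and of mean zero, then $T^\omega h\in L^1$, so $m\hat h$ is continuous. Hence $m\in C(\mathbb S^{n-1})$ and $\int T^\omega h=0$. The same applies to the adjoint. Thus $T^\omega\in\bS$, and all the $T^\omega$ are dominated by one matrix $\Omega$ from Lemma \ref{haar}(a).

Fix $r$ and $\eps$. The entries $\langle Th_Q,h_R\rangle$ of $r$-close cubes have the form $\langle T^Q\varphi,\psi\rangle$ for finitely many pairs $(\varphi,\psi)$. By condition (i), there is a finite partition $\cD=\bigcup\cA_k$ such that each $\chi_{\cA_k}$ has a Carleson jump set, and each of these functions oscillates by at most $\eps$ on $\cA_k$.

Let $\cC$ be the union of those $\cA_k$ that are Carleson. For every other $k$, choose a generic $\omega_k$ containing $\cA_k$, and put
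\[
A=\sum_kT^{\omega_k}\Delta_{\cA_k}.
\]
Then $A\in\bS$ by Corollary \ref{dyadic}(1), and $T_{(r)}\Delta_\cC\in\bS$ by Theorem \ref{sparse}. All entries of $T_{(r)}-T_{(r)}\Delta_\cC-A_{(r)}$ are at most $\eps$ in modulus, and each row and column has at most $C_r$ nonzero entries. Each nonzero column of $A$ is a column of some $T^{\omega_k}$, so $A$ is dominated by $\Omega$. Therefore
\[
\dist(T,\bS)\le\|T-T_{(r)}\|+C_r\eps+\|\Omega-\Omega_{(r)}\| .
\]
Let $\eps\to0$ and then $r\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Necessity is Proposition \ref{necessary}. Let $T$ be a tame Calder\'on--Zygmund operator, and put $T_0=T-\Pi-\Pi'^*$. The paraproducts belong to $\bS$ by Corollary \ref{dyadic}(2), so $T_0$ is tame.

We have $\|\Pi^*h_R\|\le\|\Delta_R(T1)\|_2/|R|^{1/2}$. For each $\eps>0$, the right side exceeds $\eps$ only on a Carleson family. Testing on the Haar functions of $\cD^\omega$, we get $\Pi^\omega=0$. Likewise $\Pi'^\omega=0$, so $T_0^\omega=T^\omega$. By the Arzel\`a--Ascoli theorem, $T^\omega$ is a Calder\'on--Zygmund operator with the same constants as $T$. Lemma \ref{haar}(b) and Proposition \ref{sufficient} give $T_0\in\bS$, and hence $T\in\bS$. The last assertion follows from \eqref{corner}. \qed

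\section{The Cauchy integral and the Kato square root}

\subsection{Proof of Theorem \ref{main2}(1)}
The operator $T$ is bounded \cite{CMM,David}, so it is a Calder\'on--Zygmund operator. Put $\Gamma_Q=(\Gamma^Q-\Gamma(x_Q))/\ell(Q)$. By antisymmetry, for $\varphi,\psi\in C_c^\infty$,
\[
\langle T^Q\varphi,\psi\rangle=\frac12\iint k\bigl(\Gamma_Q(x)-\Gamma_Q(y)\bigr)\bigl(\varphi(y)\overline{\psi(x)}-\varphi(x)\overline{\psi(y)}\bigr)\,dx\,dy .
\]
The integrand has an integrable majorant independent of $Q$. By Lemma \ref{stop}(2), the matrix $A(Q)=\av{\Gamma'}_Q$ has entries in $\cV$, and $\Gamma_Q(x)\to A(\omega)x$ locally uniformly along a generic $\omega$. The matrices $A(\omega)$ satisfy the same bi-Lipschitz bounds as $\Gamma$. So $T^\omega$ is convolution with $\mathrm{p.v.}\,k(A(\omega)x)$, and its matrix coefficients depend continuously on $A(\omega)$. By Lemma \ref{compose}, $T$ is tame, and Theorem \ref{main1} applies. \qed

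\subsection{Perturbed Dirac operators}
Let $D$ and $B$ be as in Theorem \ref{main2}(2). Put
\[
\Psi_t=tDB\bigl(I+t^2(DB)^2\bigr)^{-1},
\]
and define $\widetilde\Psi_t$ in the same way from $B^*$. We use the following results of Axelsson, Keith and McIntosh \cite{AKM}. See \cite{AAM} for this formulation, noting that $DB=B^{-1}(BD)B$.

The resolvents $(I\pm itDB)^{-1}$ are uniformly bounded, and $L^2=\overline{\ran D}\oplus\ker(DB)$ topologically. For all $u\in L^2$, all $M$, and all closed sets $F,F'$,
\begin{equation}\label{akm}
\int_0^\infty\|\Psi_tu\|^2\frac{dt}t\lesssim\|u\|^2,\qquad \|\chi_F\Psi_t\chi_{F'}\|\le C_M\Bigl(1+\frac{\dist(F,F')}t\Bigr)^{-M}.
\end{equation}
The operator $X=\sgn(DB)$, defined to be zero on $\ker(DB)$, is bounded. It equals $c\int_0^\infty\Psi_t^3\,dt/t$ for an absolute constant $c$.

The estimates \eqref{akm} hold for each of the families $\Xi_t=\Psi_t,\ \Psi_t^2,\ \widetilde\Psi_t$. So $\Xi_t$ acts on constant vectors and defines a matrix function $\Xi_t1$. The off-diagonal bounds and Poincar\'e's inequality give the principal part approximation \cite[Section 3.2]{AAM}:
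\begin{equation}\label{principal}
\|(\Xi_t1)\E_t\|\lesssim1,\qquad\|\Xi_tg-(\Xi_t1)\E_tg\|\lesssim t\|\nabla g\| .
\end{equation}
Applying \eqref{akm} to $\chi_{2R}$ and to $1-\chi_{2R}$ shows that $|\Xi_t1|^2\,dx\,dt/t$ is a Carleson measure.

Let $E$ be the orthogonal projection onto $\overline{\ran D}$. The nonzero eigenvalues of $D(\xi)$ have modulus at least $|\xi|/C$, so $E$ is a homogeneous multiplier that is continuous on the sphere. Thus $E\in M_N(\bS)$. The operator $Z=EBE+I-E$ is strictly accretive, hence invertible in $M_N(\bS)$. The projection onto $\ran E$ along $\ker(DB)$ is $Z^{-1}EB$. Therefore
\begin{equation}\label{XY}
X=XZ^{-1}EB=Z^{-1}YZ^{-1}EB,\qquad\text{where }Y=EBXE .
\end{equation}

Fix a real $p\in C_c^\infty(\R^n)$ equal to $1$ near the origin, and let $P_t=\Lambda_{p(t\cdot)}$. For $0<\eps<1$, put
\[
\Theta_t=cP_{\eps t}B\Psi_t^3P_{\eps t},\qquad Y_\eps=\int_0^\infty\Theta_t\frac{dt}t .
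\]
Since $B\Psi_t=\widetilde\Psi_t^*B$, we have
\begin{equation}\label{form}
\langle\Theta_tf,g\rangle=c\,\langle B\Psi_t^2P_{\eps t}f,\widetilde\Psi_tP_{\eps t}g\rangle .
\end{equation}

\begin{lemma}\label{regular}
The entries of $Y_\eps$ are Calder\'on--Zygmund operators, and $\|Y-EY_\eps E\|\lesssim\eps$.
\end{lemma}

\begin{proof}
We have $\int_0^\infty\|t\nabla P_{\eps t}f\|^2dt/t\le C_\eps\|f\|^2$. Also, $|\E_tP_{\eps t}f|\lesssim\inf_R\mathsf Mf$ on each cube $R$ of $\E_t$. So \eqref{principal} and the Carleson embedding theorem give $\int_0^\infty\|\Xi_tP_{\eps t}f\|^2dt/t\le C_\eps\|f\|^2$. By \eqref{form}, the integral defining $Y_\eps$ converges weakly to a bounded operator.

By the off-diagonal bounds, the kernel $k_t$ of $\Theta_t$ satisfies
\[
|k_t(x,y)|+t|\nabla_{x,y}k_t(x,y)|\le C_\eps t^{-n}(1+|x-y|/t)^{-n-2}.
\]
Integration in $dt/t$ gives \eqref{standard}.

The operators $t\Psi_tD=\bigl(I-(I+t^2(DB)^2)^{-1}\bigr)B^{-1}$ are uniformly bounded. For $f\in\ran E$, the coercivity of $D$ and Plancherel's theorem therefore give
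\[
\int_0^\infty\|\Psi_t(I-P_{\eps t})f\|^2\frac{dt}t\lesssim\int\!\!\int_0^\infty\frac{|1-p(\eps t\xi)|^2}{t^2|\xi|^2}\frac{dt}t\,|\hat f(\xi)|^2d\xi\lesssim\eps^2\|f\|^2 .
\]
The same holds for $\widetilde\Psi_t$. The last assertion now follows from \eqref{form} and \eqref{akm}.
\end{proof}

\begin{lemma}\label{ytame}
The entries of $Y_\eps$ are tame.
\end{lemma}

\begin{proof}
The family $G_t=(I+itD)^{-1}$ belongs to $M_N(\mathfrak B)$. So does
\[
I+(B^{-1}-I)G_t=(B^{-1}+itD)G_t .
\]
The inverses of these operators are $I+(I-B^{-1})(B^{-1}+itD)^{-1}$, which are uniformly bounded. Since $C^*$-algebras are inverse closed, the family
\begin{equation}\label{resolvent}
(I+itDB)^{-1}=B^{-1}G_t\bigl(I+(B^{-1}-I)G_t\bigr)^{-1}
\end{equation}
belongs to $M_N(\mathfrak B)$. The same holds with $-D$ in place of $D$. Hence $(\Theta_t)\in M_N(\mathfrak B)$.

The small scales require a correction. Put
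\[
W_t=c\,\E_t(\widetilde\Psi_t1)^*B(\Psi_t^21)\E_t,\qquad W=\int_0^\infty W_t\frac{dt}t .
\]
Then $Wf=\sum_Ra_R\av f_R\chi_R$ with $\sum_{R\subset R'}|a_R||R|\lesssim|R'|$, by the Carleson measure estimates. So $W\in M_N(\bS)$ by Corollary \ref{dyadic}(3), and its entries are tame.

Let $\hat\varphi,\hat\psi\in C_c^\infty(\R^n\setminus\{0\};\mathbb C^N)$. Let $\delta$ be a power of $2$ so small that $P_{\eps s}$ fixes $\varphi$ and $\psi$ for $s\le\delta$. By \eqref{form} and \eqref{principal},
\[
\langle(\Theta_s^Q-W_s^Q)\varphi,\psi\rangle=O(s)\qquad(s\le\delta),
\]
uniformly in $Q$. Therefore
\begin{equation}\label{split}
\langle(Y_\eps-W)^Q\varphi,\psi\rangle=\int_\delta^\infty\langle\Theta_s^Q\varphi,\psi\rangle\frac{ds}s-\int_\delta^\infty\langle W_s^Q\varphi,\psi\rangle\frac{ds}s+O(\delta).
\end{equation}

The second integral is the sum of $|R|\langle a_{\tau_QR}\av\varphi_R,\av\psi_R\rangle$ over $R\in\tau_Q^{-1}\cD$ with $\ell(R)>\delta$. The terms for which $R$ is not $r$-close to $Q_0$ have a sum that tends to zero as $r\to\infty$, uniformly in $Q$. Each set $\{R:|a_R|>\eta\}$ is Carleson. So this integral tends to zero along every generic ultrafilter.

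In the first integral, the integrand vanishes for large $s$ and is continuous in $s$, uniformly in $Q$. By Proposition \ref{necessary}, this integral belongs to $\cV$. Letting $\delta\to0$ in \eqref{split}, we obtain condition (i) for $Y_\eps-W$. For generic $\omega$, we also obtain $a\in M_N(\mathcal M)$, independent of $\varphi$ and $\psi$, such that
\[
\langle(Y_\eps-W)^\omega\varphi,\psi\rangle=\lim_{\delta\to0}\int_\delta^\infty\langle\Lambda_{a(s\cdot)}\varphi,\psi\rangle\frac{ds}s .
\]
For fixed $s$, the operators $W_s^Q$ tend weakly to zero along $\omega$. So the last integrand is $O(s)$, and the integral converges absolutely at zero. This form is invariant under translations and dilations, which is condition (ii).
\end{proof}

\subsection{Proof of Theorem \ref{main2}(2) and (3)}
By Lemmas \ref{regular} and \ref{ytame} and Theorem \ref{main1}, we have $Y\in M_N(\bS)$. Then \eqref{XY} gives $X\in M_N(\bS)$.

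To compute the symbol, let $x$ be a Lebesgue point of $B$ at which \eqref{symbol} holds for $X$. Write $\Psi_s[B]$ to show the dependence on $B$. By \eqref{resolvent}, $\Psi_s[B^{x,t}]\to\Psi_s[B(x)]$ strongly as $t\to0$. Since $\|\Psi_s\Psi_1\|\lesssim\min(s,1/s)$, we may pass to the limit in $X\Psi_1=c\int\Psi_s^3\Psi_1\,ds/s$, written for the coefficients $B^{x,t}$. This shows that $\Lambda_{\sigma(X)(x,\cdot)}=\sgn(DB(x))$ on the range of $\Psi_1[B(x)]$, which is dense in $\ran E$. The first identity in \eqref{XY} extends the equality to all of $L^2$.

For (3), take
\[
D=\begin{pmatrix}0&-\operatorname{div}\\ \nabla&0\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\0&A\end{pmatrix}.
\]
Then $(\sqrt Lu,0)=B\sgn(DB)(0,\nabla u)$; see \cite[Section 2.1]{AAM}. Thus $\sqrt L(-\Delta)^{-1/2}$ is the upper right block of $X$ multiplied by $\nabla(-\Delta)^{-1/2}$. The same identity for the constant matrix $A(x)$ gives the symbol. \qed

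\section{Quasiconformal changes of variables}

For $w\in A_\infty$ and $d\mu=w\,dx$, let $W:L^2(dx)\to L^2(\mu)$ now denote the unitary operator with $Wh_Q=h_Q^\mu$.

\begin{lemma}\label{weight}
The unitary operator $w^{1/2}W$ on $L^2(dx)$ belongs to $\bS$.
\end{lemma}

\begin{proof}
The function $\beta=\log w$ lies in $\mathrm{BMO}$, and $e^{\av\beta_Q}\approx\av w_Q$. By the reverse H\"older inequality, the functions $e^{\beta^{[Q]}}$ are uniformly integrable on balls. We have
\[
\log\av w_Q=\av\beta_Q+\log\int_{Q_0}e^{\beta^{[Q]}},
\]
and the last term belongs to $\cV$ by Lemma \ref{trig}. Let $\eps$ be small. Using also Lemma \ref{stop}(1), we find a Carleson family $\cC\supset\cC_0$, containing the siblings of each of its members, such that
\[
\bigl|\av w_Q/\av w_{S(Q)}-1\bigr|\le\eps\qquad(Q\in\cD).
\]

Call $Q$ a \emph{leaf} if its children belong to $\cC$. The leaves form a Carleson family $\mathcal L$. By the reverse H\"older inequality and Theorem \ref{sparse}, $w^{1/2}W\Delta_{\mathcal L}\in\bS$.

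For $S\in\cC$, let $\E_S$ be the conditional expectation on $S$, for Lebesgue measure, with respect to the cubes in the tree of $S$. It averages over the leaves of this tree, and it is the identity on the remaining set $Z_S\subset S$. The sets $Z_S$ are disjoint. Put $w_S=\E_Sw/\av w_S$, so that $|w_S-1|\le\eps$ on $S$.

If $Q$ is in the tree of $S$ and is not a leaf, the Gram--Schmidt process gives
\[
\av w_S^{1/2}h_Q^\mu=h_Q+r_Q+d_Q\frac{\chi_Q}{|Q|},\qquad r_Q\in\ran\Delta_Q,\quad\|r_Q\|_2\lesssim\eps .
\]
Since $\int h_Q^\mu w_S=0$, we have $|d_Q|\lesssim\|\Delta_Qw_S\|_2$. Hence $\sum_{Q\subset R}|d_Q|^2\lesssim\eps^2|R|$ within this tree.

Given $f\in L^2$, put $u_S=\E_Sf-\av f_S\chi_S$. The $u_S$ are orthogonal, and their sum is $(I-\Delta_{\mathcal L})f$. The dual form of the Carleson embedding theorem gives $\|\av w_S^{1/2}Wu_S-u_S\|_2\lesssim\eps\|u_S\|_2$. This difference lies in the range of $\E_S$. Therefore
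\[
\bigl\|Wu_S-\av w_S^{-1/2}u_S\bigr\|_{L^2(\mu)}\lesssim\eps\|u_S\|_2 .
\]
Subtract from each of these errors its $\mu$-mean on $S$. This does not increase their norms, and it makes them mutually orthogonal in $L^2(\mu)$. The $\mu$-mean of $Wu_S$ is zero, and that of $\E_Sf$ is $\av{fw_S}_S$. Thus $w^{1/2}W(I-\Delta_{\mathcal L})$ is within $O(\eps)$ of the operator
\[
f\mapsto\sum_{S\in\cC}\Bigl(\frac w{\av w_S}\Bigr)^{1/2}\Bigl(\chi_{Z_S}f+\sum_{Q\in\mathcal L,\ S(Q)=S}\av f_Q\chi_Q-\av{fw_S}_S\chi_S\Bigr).
\]
The first term is multiplication by a bounded function. The other two belong to $\bS$ by the reverse H\"older inequality and Theorem \ref{sparse}.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
A homeomorphism of class $W^{1,n}_{\rm loc}$ is differentiable almost everywhere and satisfies the change of variables formula \cite{HK}. Since $w=|\det f'|>0$ almost everywhere, $f$ and $f^{-1}$ preserve null sets, and $U_f$ is unitary.

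Suppose that $f$ is quasiconformal, that is, $|f'|^n\le Kw$ almost everywhere. Then $w\in A_\infty$ by Gehring's theorem \cite{Gehring73}. Moreover, $f$ is quasisymmetric with a power modulus \cite{Heinonen}. In particular, for some $\alpha>0$,
\[
|f(x)-f(y)|^n\approx V(x,y),\qquad\frac{|f(x)-f(x')|}{|f(x)-f(y)|}\lesssim\Bigl(\frac{|x-x'|}{|x-y|}\Bigr)^\alpha\quad\text{if }|x-x'|\le|x-y| .
\]
It follows that $Tg=\bigl(R_j(g\circ f^{-1})\bigr)\circ f$ is a Calder\'on--Zygmund operator on $L^2(\mu)$. It is skew-adjoint, and $\int Th_Q^\mu\,d\mu=\int R_j(h_Q^\mu\circ f^{-1})\,dx=0$. By Lemma \ref{haar}(a), the operator $T'=W^*TW$ satisfies $\|T'-T'_{(r)}\|\to0$.

We compute its generic limits. Put $\beta=\log w$, $a=w^{-1/n}f'\in L^\infty$, and
\[
f_Q=\frac{f^Q-f(x_Q)}{\ell(Q)\,e^{\av\beta_Q/n}},\qquad\text{so that}\qquad f_Q'=a^Qe^{\beta^{[Q]}/n}.
\]
The maps $f_Q$ are uniformly quasisymmetric, $f_Q(0)=0$, and $|f_Q(Q_0)|\approx1$. So they and their inverses are locally equicontinuous. By Lemma \ref{trig}, the matrix $A(Q)=\int_{Q_0}f_Q'$ has entries in $\cV$. Along a generic $\omega$, the maps $f_Q$ converge locally uniformly to the linear map $A=A(\omega)$. These limits lie in a fixed compact subset of $GL_n(\R)$, and $f_Q^{-1}\to A^{-1}$ locally uniformly.

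Let $R\in\cD^\omega$. Let $g_{Q,R}^i$ be obtained by the Gram--Schmidt process in $L^2(dx)$ from $\chi_R\circ f_Q^{-1}$ and the functions $h_R^i\circ f_Q^{-1}$. Since $R_j$ commutes with translations and dilations,
\[
\langle T'^Qh_R,h_{R'}\rangle=\langle R_jg_{Q,R},g_{Q,R'}\rangle\qquad\text{whenever }R,R'\in\tau_Q^{-1}\cD .
\]
For every cube $I$, we have $\chi_{f_Q(I)}\to\chi_{A(I)}$ in $L^2$. Hence $g_{Q,R}\to U_A^*h_R$, and
\[
T'^\omega=U_AR_jU_A^* .
\]
This is a smooth homogeneous multiplier that depends continuously on $A$. By Lemma \ref{compose}, $T'$ is tame. By Proposition \ref{sufficient}, $T'\in\bS$. Lemma \ref{weight} now gives
\[
U_fR_jU_f^*=(w^{1/2}W)\,T'\,(w^{1/2}W)^*\in\bS .
\]
Also $U_fbU_f^*=b\circ f$ for $b\in L^\infty$. Thus $U_f\bS U_f^*\subset\bS$. Equality follows because $f^{-1}$ is quasiconformal.

Now let $f$ be any map as in the theorem with $U_f\bS U_f^*=\bS$. For almost every $x$, the maps $f_t(y)=(f(x+ty)-f(x))/t$ tend locally uniformly to the invertible map $f'(x)$, and their Jacobians converge in $L^1_{\rm loc}$. So the unitary operators $U_{f_t}$ tend strongly to $U_{f'(x)}$. Since
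\[
(U_fTU_f^*)^{x,t}=U_{f_t}T^{f(x),t}U_{f_t}^*,
\]
formula \eqref{equiv} follows from \eqref{symbol}.

Finally, put $M_x=(f'(x)^{\mathsf T})^{-1}$. An element of $L^\infty\otimes C(\mathbb S^{n-1})$ is equicontinuous in $\xi$, for $x$ outside a null set. By \eqref{equiv} for the Riesz transforms, the maps $\xi\mapsto M_x\xi/|M_x\xi|$ are equicontinuous. Let $s_1\ge s_n$ be the extreme singular values of $M_x$, with orthonormal right singular vectors $e_1,e_n$. The images of $e_n$ and $e_n+(s_n/s_1)e_1$ make the angle $\pi/4$. So $s_n/s_1$ is essentially bounded below, and $f$ is quasiconformal. \qed

\subsection{Manifolds}
Let $X$ be a closed manifold of dimension $n\ge2$ with an atlas whose transition maps are locally quasiconformal. Let $L^2(X)$ be the Hilbert space of half-densities. Following the smooth construction in \cite{KSZ}, let $\bS(X)$ consist of the bounded operators $T$ such that $[T,\varphi]$ is compact for all $\varphi\in C(X)$, and $\varphi T\varphi$, read in a chart, belongs to $\bS$ whenever $\varphi$ is supported in that chart.

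\begin{corollary}\label{manifold}
The set $\bS(X)$ is a $C^*$-algebra that depends only on the quasiconformal structure of $X$. The local symbols define a $*$-homomorphism from $\bS(X)$ to the bounded functions on the measurable cosphere bundle.
\end{corollary}

\begin{proof}
By Theorem \ref{sparse}, $\bS$ contains the compact operators. They have symbol zero by \eqref{symbol}. It follows that $\bS(X)$ is a $C^*$-algebra and that the local symbols are multiplicative. Near each point, a transition map agrees with a quasiconformal homeomorphism of $\R^n$ \cite{Gehring67}. Take a fine finite partition of unity $\{\varphi_i\}$. If $\varphi_i$ and $\varphi_j$ have disjoint supports, then $\varphi_iT\varphi_j$ is compact. Otherwise both supports lie in one small ball, and Theorem \ref{main3} transfers $\varphi_iT\varphi_j$ and its symbol to any compatible chart.
\end{proof}

\section{Hankel operators}

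We pass to the upper half-plane. Up to a sign, $J$ becomes the reflection $g(x)\mapsto g(-x)$, and $H=H_\phi$ becomes $J(I-P)\phi P$. The real diameter becomes the imaginary axis. So the condition of Theorem \ref{main4} reads
\begin{equation}\label{cone}
\|Hk_{x+it}\|\to0\qquad\text{as }|x|/t\to\infty .
\end{equation}
The next lemma is a translation invariant form of the localization estimate in \cite[Section 4]{Sang}.

\begin{lemma}\label{tight}
If $T\in\bS(\R)$ and $\varphi\in L^2$, then $\sup_{x,t}\|\chi_{\{|y|>L\}}T^{x,t}\varphi\|\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By approximation, assume that $T$ is a product of generators and that $\varphi$ has compact support. The weight $(1+|y|)^{1/2}$ lies in $A_2$. So the operators $T^{x,t}$ are uniformly bounded on the corresponding weighted space.
\end{proof}

\subsection{Proof of Theorem \ref{main4}}
Suppose that $H\in\bT$. Then both $H$ and $JH$ belong to $\bS$. Given $\eps>0$, Lemma \ref{tight} provides $L$ such that $Hk_{x+it}$ has norm at most $\eps$ outside $[x-Lt,x+Lt]$, and also outside the reflected interval. If $|x|>Lt$, the two intervals are disjoint, so $\|Hk_{x+it}\|\le2\eps$.

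Conversely, assume \eqref{cone}. Let $\beta\in\mathrm{BMO}$ be the antianalytic part of $\phi$. Then $H=J[\beta,P]P$ and
\[
\|Hk_z\|^2=\int|\beta-\beta(z)|^2|k_z|^2 .
\]
Let $\eta(\delta)$ be the supremum of the mean oscillations of $\beta$ over intervals with $|I|\le10\delta\dist(I,0)$. By \eqref{cone}, $\eta(\delta)\to0$ as $\delta\to0$.

We smooth $\beta$ as in Sarason's theorem on $\mathrm{VMO}$ \cite{Sarason}, using dilations in place of translations. Let $\rho$ be a smooth probability density on $[-1,1]$, and put
\[
\beta_\delta(x)=\int\beta(xe^{\delta u})\rho(u)\,du .
\]
Let $\delta$ be small. If $|I|\le\delta\dist(I,0)$, then $\beta_\delta$ varies by $O(\eta(\delta))$ on $I$. On each interval $\pm[(1+\delta)^k,(1+\delta)^{k+1}]$, the mean of $|\beta-\beta_\delta|$ is $O(\eta(\delta))$. If $|I|>\delta\dist(I,0)$, then $I\setminus\{0\}$ is covered by such intervals of total length $O(|I|)$. Hence $\|\beta-\beta_\delta\|_{\mathrm{BMO}}\lesssim\eta(\delta)$. Since $\|[b,P]\|\lesssim\|b\|_{\mathrm{BMO}}$, the operators $J[\beta_\delta,P]P$ tend to $H$ in norm.

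For fixed $\delta$, the functions $x\beta_\delta'(x)$ and $\beta_\delta(x)-\beta_\delta(-x)$ are bounded. So the kernel of $J[\beta_\delta,P]$ is bounded by a constant times
\[
\Bigl|\frac{\beta_\delta(-x)-\beta_\delta(y)}{x+y}\Bigr|\le C_\delta\,\frac{1+\bigl|\log|x/y|\bigr|}{|x|+|y|}.
\]
Split it over the sets $2^{k-1}\le\max(|x|,|y|)<2^k$. After rescaling, the pieces are bounded in $L^4(\R^2)$. Theorem \ref{sparse}, for the intervals $[0,2^k)$, gives $J[\beta_\delta,P]\in\bS$. Thus $H=PHP\in P\bS P=\bT$. \qed

\begin{remark}
Every Hankel operator is tame, with $H^\omega=0$. Indeed, $|x_Q|/\ell(Q)\to\infty$ along generic ultrafilters, and Lemma \ref{tight} applies to $JH$. So Theorem \ref{main4} shows that the kernel hypothesis in Theorem \ref{main1} cannot be dropped.
\end{remark}

\section{AI Disclosure}
This paper was written by an AI system and has not been refereed.

\end{document}
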